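\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathbf{G}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\re}{Re}

\title[Limits of Dirichlet tessellations]{Ideal Poisson--Voronoi tessellations as limits of Dirichlet tessellations}
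\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ideal Poisson--Voronoi tessellations of a symmetric space are built from independent random points. We show that they also arise from single orbits of cocompact lattices. Let $\X$ be a product of hyperbolic planes and hyperbolic $3$-spaces, or $\SL(d,\R)/\SO(d)$ with $d\geq 20$. For the Riemannian metric, for every polyhedral Finsler metric, and for the Selberg invariant, we construct congruence lattices whose Dirichlet tessellations, seen from a random point, converge to the corresponding ideal Poisson--Voronoi tessellation. For other irreducible symmetric spaces the same result follows from the Sarnak--Xue density hypothesis.

As a consequence we obtain closed locally symmetric manifolds of higher rank in which the distance to a random point has bounded fluctuations and an explicit limit law.
\end{abstract}

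\maketitle
\tableofcontents

\section{Introduction}

Let $\X=G/K$ be a symmetric space of non-compact type with base point $o$, and let $\delta$ be an invariant distance on $\X$. A torsion-free lattice $\Delta\subset G$ has a \emph{Dirichlet domain}
\[
\{x\in \X\mid \forall \gamma\in\Delta,\ \delta(x,o)\leq \delta(x,\gamma o)\},
\]
whose translates form the Voronoi tessellation of the orbit $\Delta o$. When the covolume is large, an observer placed at random in $\Delta\backslash\X$ is far from every point of the orbit. We ask what the tessellation looks like near this observer.

If the orbit is replaced by a Poisson point process of the same density, the answer is the \emph{ideal Poisson--Voronoi tessellation}. It was studied in hyperbolic space by D'Achille--Curien--Enriquez--Lyons--\"Unel \cite{DCELU}, and in higher rank by Fr\k{a}czyk--Mellick--Wilkens \cite{FMW}, who found that any two of its cells share an unbounded side. Davalo--Riestenberg--Wienhard \cite{DRW} constructed it for polyhedral Finsler metrics and for the Selberg invariant, and determined for which of these the sides are bounded.

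\medskip

These tessellations have had striking applications to lattices, namely to Cheeger constants of surfaces \cite{BCP} and to the number of generators in higher rank \cite{FMW}. In both applications one first scatters many auxiliary random points in $\Delta\backslash \X$. A Dirichlet tessellation has no such randomness, since it comes from a single point of the quotient. In higher rank there is also very little freedom in the choice of $\Delta$, because all irreducible lattices are arithmetic. Nevertheless, we show that Dirichlet tessellations of arithmetic lattices can converge to the ideal Poisson--Voronoi tessellation.

\subsection{The Dirichlet process of a lattice}

By a \emph{gauge} on $\X$ we mean one of the following functions $\delta\colon\X\times\X\to\R$:
\begin{itemize}
\item[-] the Riemannian distance defined by the Killing form;
\item[-] an invariant polyhedral Finsler distance, possibly asymmetric;
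\item[-] for $\X=\SL(d,\R)/\SO(d)$, the Selberg invariant $\frac12\log\frac1d\Tr(xy^{-1})$.
\end{itemize}
Let $m_t$ be the volume of a ball of radius $t$, and let $\iota_t(y)$ be the function $\delta(\cdot,y)-t$. The measures $m_t^{-1}(\iota_t)_*\vol$ converge to a measure $\mu$ on the space of horofunctions. The ideal Poisson--Voronoi tessellation is the Voronoi diagram of a Poisson process of intensity $\mu$.

Given a torsion-free lattice $\Delta$, choose $t$ with $m_t=\vol(\Delta\backslash\X)$, and choose $g$ uniformly in $\Delta\backslash G$. The \emph{Dirichlet process} of $\Delta$ is the random set of functions
\[
\Pi_\Delta=\{\iota_t(g^{-1}\gamma o)\mid \gamma\in\Delta\}.
\]
Its Voronoi diagram is the Dirichlet tessellation of $\Delta$, translated by $g^{-1}$.

\begin{mainthm}\label{thm:main}
Let $\X=(\HH^2)^u\times(\HH^3)^v$ with $u+v\geq1$, or $\X=\SL(d,\R)/\SO(d)$ with $d\geq 20$. For every gauge on $\X$ there are torsion-free irreducible cocompact congruence lattices $\Delta_i$, with covolume tending to infinity, such that $\Pi_{\Delta_i}$ converges in law to the Poisson process of intensity $\mu$.

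In particular the Dirichlet tessellations of $\Delta_i$, seen from a random point, converge to the ideal Poisson--Voronoi tessellation.
\end{mainthm}

The last sentence is made precise in Lemma \ref{lem:consequences}. The lattices can be taken inside one fixed arithmetic group. The restriction on $\X$ comes only from the spectral estimates that we use.

\begin{mainthm}\label{thm:conditional}
Let $\Gamma$ be an irreducible cocompact arithmetic lattice, as in Section \ref{subsec:congruence}, acting on any symmetric space $\X$ of non-compact type. If $\Gamma$ satisfies the Sarnak--Xue density hypothesis (Definition \ref{def:density}), then the conclusion of Theorem \ref{thm:main} holds for every gauge on $\X$, with $\Delta_i\subset\Gamma$.
\end{mainthm}

We stress two limitations. For a general space $\X$ the result is conditional. Moreover, the groups $\Delta_i$ come from a random construction and may depend on the gauge. We do not know whether the principal congruence subgroups themselves have this property.

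\subsection{Distances and facets}

Let $\Delta_i$ be as in Theorem \ref{thm:main} or \ref{thm:conditional}, let $V_i=\vol(\Delta_i\backslash\X)$, and let $m_{t_i}=V_i$. We write $h$ for the exponential growth rate of $m_t$.

\begin{maincor}\label{cor:distance}
For $c>0$ and $k\geq0$, a ball $\{x\mid\delta(x,o)\leq t\}$ of volume $cV_i$ covers a proportion $e^{-c}c^k/k!+o(1)$ of $\Delta_i\backslash\X$ exactly $k$ times. In particular, if $x$ is uniform in $\Delta_i\backslash \X$, then for all $R\in\R$
\[
\mathbb{P}\big(\delta(x,\Delta_io)>t_i+R\big)\longrightarrow\exp(-e^{hR}).
\]
\end{maincor}

The closest earlier results concern \emph{optimal lifting}, which says that a ball of volume $V^{1+\epsilon}$ covers most of a congruence quotient of volume $V$. Golubev--Kamber \cite{GK2} derived this from the density hypothesis of \cite{SX}, and Assing--Blomer \cite{AB} and Jana--Kamber \cite{JK} proved it for norm balls in $\SL(d,\Z)$ at squarefree level. For hyperbolic surfaces without exceptional spectrum, \cite{GK1} locates the typical distance up to $O(\log\log V)$. To our knowledge, no limit law was known for any sequence of irreducible closed manifolds of higher rank.

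The bounded sides found in \cite{DRW} are also visible in the lattices.

\begin{maincor}\label{cor:facets}
If the gauge is the Selberg invariant, the Dirichlet domain of $\Delta_i$ has at least $cV_i$ facets for large $i$, where $c>0$ depends only on $d$.
\end{maincor}

In contrast, for $d\geq3$ these groups are generated by $o(V_i)$ elements \cite{FMW}.

\subsection{Random congruence subgroups}

Our lattices are kernels of random homomorphisms to finite abelian groups. Subgroups of this kind are familiar from the theory of subgroup growth \cite{Lub}. Passing to such a kernel thins the orbit by \emph{linear hashing} \cite{ADMPT,JKZ}. The survivals of different points are then pairwise independent, but they are not independent: if the labels of four points satisfy $z_1+z_2=z_3+z_4$ and three of the points survive, so does the fourth.

We therefore thin twice. The first thinning takes place in $\Gamma(q)/\Gamma(q^2)$ for a large prime $q$. It starts at a scale where spectral methods give equidistribution, and it leaves the observer with a large but bounded number of equidistributed points. Pairwise independence is enough for this step.

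The second thinning is done in characteristics $2$ and $3$ at the same time. A set cannot have many additive relations which hold in both characteristics, and we show that this forces Poisson statistics (Proposition \ref{prop:hash}). Thus we never have to estimate correlations of three or more lattice points. Mixing these two moduli to destroy linear structure is also a design principle in cryptography \cite{BIPSW}.

\subsection{Organization of the paper}

Section \ref{sec:prelim} collects the background. In Section \ref{sec:hash} we study thinning in two characteristics. In Section \ref{sec:random} we construct the lattices from two counting properties, which we verify in Section \ref{sec:spectral}. The corollaries are proved in Section \ref{sec:corollaries}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Gauges and horofunctions}

Let $G$ be a connected semisimple Lie group with finite center. We allow compact factors, which act trivially on $\X$. Let $K$ be the stabilizer of $o$, and normalize the Haar measure so that it projects to $\vol$. For a lattice $\Lambda$, let $V(\Lambda)$ be the measure of $\Lambda\backslash G$. It equals $\vol(\Lambda\backslash\X)$ when $\Lambda$ is torsion-free.

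Let $\kappa\colon G\to\overline{\mathfrak a^+}$ be the Cartan projection, let $W$ be the Weyl group, and let $\rho$ be the half sum of the positive roots with multiplicity. We put
\[
\ell(g)=2\rho(\kappa(g)).
\]
This function is proper, subadditive and invariant under inversion.

Fix a gauge $\delta$. It is Lipschitz in each variable for the Riemannian metric. The sets
\[
B_t=\{g\in G\mid\delta(o,go)\leq t\},\qquad U_t=\{x\in\X\mid\delta(x,o)\leq t\}=B_t^{-1}o
\]
both have measure $m_t$. Let $\DD$ be the closure of $\bigcup_t\iota_t(\X)$ in $C(\X)$, and let
\[
C_R=\{\xi\in\DD\mid\xi(o)\leq R\}.
\]
The space $\DD$ is locally compact, and $C_R\setminus C_{R'}$ is relatively compact for all real $R'<R$.

\begin{prop}[\cite{FMW,DRW}]\label{prop:measure}
There are $h>0$ and a $G$-invariant Radon measure $\mu$ on $\DD$ such that, as $t\to\infty$,
\[
m_t^{-1}(\iota_t)_*\vol\to\mu\ \text{ vaguely},\qquad m_{t+R}/m_t\to e^{hR}=\mu(C_R).
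\]
Moreover $\ell\leq ht+O(1)$ on $B_t$.
\end{prop}

For the Riemannian metric this is \cite[Section 3]{FMW}, and for polyhedral metrics it is \cite[Section 5]{DRW}. In both cases $h$ is the maximum of $2\rho$ on the unit ball of $\mathfrak a$, which gives the last assertion. The Selberg case follows from the polyhedral case through the homeomorphism of \cite[Section 7.1]{DRW}, which changes each function by a bounded amount.

In particular, for fixed $R$ we have
\begin{equation}\label{eq:length}
e^{\ell(g)}\leq m_t^{1+o(1)}\qquad\text{for all } g\in B_{t+R}.
\end{equation}

\subsection{Convergence of tessellations}

We use the vague topology on locally finite configurations in $\DD$, and write $\Pi(f)=\sum_{\xi\in\Pi}f(\xi)$. Point processes $\Pi_i$ converge in law to the Poisson process of intensity $\mu$ if and only if, for every non-negative $f\in C_c(\DD)$,
\begin{equation}\label{eq:laplace}
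\E\, e^{-\Pi_i(f)}\longrightarrow\mathcal L(f):=\exp\Big(-\int(1-e^{-f})\,d\mu\Big).
\end{equation}
By unfolding, the intensity of $\Pi_\Delta$ is $m_t^{-1}(\iota_t)_*\vol$. Hence for Dirichlet processes with $V(\Delta_i)\to\infty$ the intensities are locally bounded, and it is enough to check \eqref{eq:laplace} on a suitable countable dense family $f_1,f_2,\dots$. We fix such a family. Since $\mu$ is infinite, we may assume $\mathcal L(f_1)<1/4$.

\begin{lem}\label{lem:consequences}
Suppose that $V(\Delta_i)\to\infty$ and that $\Pi_{\Delta_i}$ converges in law to the Poisson process $\Pi$ of intensity $\mu$. Then for every $R$ the finite configuration $\Pi_{\Delta_i}\cap C_R$ converges in law to $\Pi\cap C_R$. For all $x_1,\dots,x_k\in\X$, the partition of these points according to their Voronoi cells converges in law.
\end{lem}

\begin{proof}
The set $C_R\setminus C_{R'}$ is relatively compact, with boundary of measure zero. The expected number of points of $\Pi_{\Delta_i}$ in $C_{R'}$ tends to $e^{hR'}$. Letting $R'\to-\infty$ gives the first assertion.

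For large $R$, the process $\Pi$ meets $C_R$ with probability close to one. The functions in $\DD$ are uniformly Lipschitz. So if a configuration meets $C_R$, its Voronoi diagram on a given compact set is determined by its points in a larger, fixed cylinder. Finally, the image of $\mu$ under $\xi\mapsto\xi(x)$ has no atoms, by $G$-invariance. Thus almost surely a single function of $\Pi$ is minimal at each of $x_1,\dots,x_k$, and the partition is stable under small perturbations.
\end{proof}

\subsection{Congruence subgroups}\label{subsec:congruence}

Let $\GG\subset\GL_N$ be a simply connected, almost $\Q$-simple, $\Q$-anisotropic group such that $G=\GG(\R)$ is non-compact. Then $\Gamma=\GG(\Z)$ is an irreducible cocompact lattice. Let $\Gamma(n)$ be its principal congruence subgroup of level $n$. We use the following standard facts \cite{PR}.
\begin{itemize}
\item[-] The group $\Gamma(n)$ is torsion-free for $n\geq3$.
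\item[-] If a prime $q$ divides $n$, then $\Gamma(n)/\Gamma(nq)$ is an $\F_q$-vector space.
\item[-] There is $n_0$ such that $\Gamma/\Gamma(n)=\GG(\Z/n)$ for all $n$ prime to $n_0$ (strong approximation). If such an $n$ has a bounded number of prime factors, then $V(\Gamma(n))\asymp n^{\dim\GG}$.
\item[-] For large primes $p$, the group $\GG(\F_p)$ contains $\SL(2,\F_p)$ or its quotient by the center. In particular it has elements of orders $2$ and $3$.
\end{itemize}
All levels in this paper are prime to $n_0$.

\section{Thinning in two characteristics}\label{sec:hash}

For a finite subset $Z$ of an abelian group, let $\mathcal E(Z)$ be the number of solutions of $z_1+z_2=z_3+z_4$ in $Z$.

\begin{lem}\label{lem:energy}
Suppose that $Z\subset\F_2^s\times\F_3^s$ projects injectively to each factor. Then for every $\epsilon>0$ we have $\mathcal E(Z)\leq\epsilon|Z|^3+O_\epsilon(1)$, uniformly in $s$.
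\end{lem}

\begin{proof}
Assume $\mathcal E(Z)>\epsilon|Z|^3$. By the Balog--Szemer\'edi--Gowers theorem \cite[Section 2.5]{TV}, there is $Z'\subset Z$ with $|Z'|\geq|Z|/C$ and $|Z'-Z'|\leq C|Z'|$, where $C$ depends only on $\epsilon$. By the Pl\"unnecke--Ruzsa inequality \cite[Section 6.5]{TV}, the sum of seven copies of $Z'$ has at most $C^7|Z'|$ elements.

For $z=(x,y)$ and $z'=(x',y')$ in $Z'$ we have $3z+4z'=(x,y')$. These $|Z'|^2$ elements are distinct. Hence $|Z'|\leq C^7$ and $|Z|\leq C^8$.
\end{proof}

\begin{prop}\label{prop:hash}
Fix $C>0$. Let $a\geq1$ and $M=6^a$, and let $S$ be a set with $|S|\leq CM$. For $p=2,3$, let $x_p\colon S\to\F_p^s\setminus\{0\}$ be a labelling in which any two distinct points have linearly independent labels. Let $L_p\colon\F_p^s\to\F_p^a$ be independent uniformly random linear maps, and put
\[
S^*=\{\sigma\in S\mid L_2x_2(\sigma)=0,\ L_3x_3(\sigma)=0\}.
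\]
Then for every $w\colon S\to[0,1]$,
\[
\E\prod_{\sigma\in S^*}(1-w(\sigma))=\exp\Big(-\frac1M\sum_{\sigma\in S}w(\sigma)\Big)+o(1)
\]
as $a\to\infty$, uniformly in $s$, $S$, the labellings and $w$.
\end{prop}

\begin{proof}
By the Bonferroni inequalities, it is enough to show for each fixed $k$ that
\begin{equation}\label{eq:moment}
\sum_{\sigma_1,\dots,\sigma_k\text{ distinct}}\mathbb P(\sigma_1,\dots,\sigma_k\in S^*)\prod_{i}w(\sigma_i)=\Big(\frac1M\sum_\sigma w(\sigma)\Big)^k+o(1).
\end{equation}
If the labels of the tuple have ranks $r_2$ and $r_3$, the probability in \eqref{eq:moment} is $2^{-ar_2}3^{-ar_3}$. Call the tuple \emph{dependent} if $\min(r_2,r_3)<k$. We will show that the sum of these probabilities over the dependent tuples is $o(1)$. Each probability is at least $M^{-k}$, so there are then only $o(M^k)$ dependent tuples. The other tuples have probability exactly $M^{-k}$, and \eqref{eq:moment} follows.

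\medskip

The \emph{type} of a tuple is the pair of spaces of linear relations among its labels, in $\F_2^k$ and in $\F_3^k$. There are $O_k(1)$ types. Fix a dependent type, and let $\mathcal N$ be the number of tuples of that type. For $J\subset\{1,\dots,k\}$, let $r_p(J)$ be the rank of the labels indexed by $J$, and let $\mathcal N_J$ be the number of subtuples $(\sigma_i)_{i\in J}$ which occur.

Each labelling is injective, so a point is determined by any family of points whose labels span its label. Therefore, for $p=2$ and for $p=3$,
\begin{equation}\label{eq:count}
\mathcal N_J\leq|S|^{r_p(J)},\qquad \mathcal N\leq \mathcal N_J\,|S|^{r_p-r_p(J)}.
\end{equation}
If $r_2\neq r_3$, put $r=\min(r_2,r_3)$. Then $\mathcal N\leq(CM)^r$ and the probability is at most $2^{-a}M^{-r}$. So the type contributes $o(1)$.

\medskip

Suppose now that $r_2=r_3=r<k$. We must show that $\mathcal N=o(M^r)$. Let $J$ be minimal among the sets which are dependent in at least one labelling. Then $|J|\geq3$.

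Assume first that $J$ is dependent in only one labelling. We use that labelling in the first inequality of \eqref{eq:count} and the other labelling in the second. This gives $\mathcal N\leq|S|^{|J|-1}|S|^{r-|J|}=O(M^{r-1})$.

Assume next that $J$ is dependent in both labellings. By minimality $r_2(J)=r_3(J)=|J|-1$, and both relations on $J$ have all their coefficients non-zero. Put $z(\sigma)=(x_2(\sigma),x_3(\sigma))$ and $Z=z(S)$. The non-zero elements of $\F_3$ are $\pm1$, and signs do not matter in $\F_2$. So the two relations combine into a single equation
\[
\sum_{i\in J}\pm z(\sigma_i)=0,
\]
with signs that can be fixed in terms of the type. Averaging over the characters of $\F_2^s\times\F_3^s$, and using Cauchy--Schwarz and Lemma \ref{lem:energy}, we get
\[
\mathcal N_J\leq\operatorname{avg}|\widehat{1_Z}|^{|J|}\leq|S|^{|J|-3}\big(|S|\,\mathcal E(Z)\big)^{1/2}=o(M^{|J|-1}).
\]
Now \eqref{eq:count} gives $\mathcal N=o(M^r)$.
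\end{proof}

\section{Random congruence subgroups}\label{sec:random}

We fix $\Gamma$ as in Section \ref{subsec:congruence}, and a gauge on $\X$.

\subsection{Admissible sequences}

We say that a sequence of lattices $\Lambda$ \emph{equidistributes at scale $t$}, where $t\to\infty$ along the sequence, if for every $f\in C_c(\DD)$ and for $g$ uniform in $\Lambda\backslash G$,
\[
\frac{V(\Lambda)}{m_t}\sum_{\lambda\in\Lambda}f(\iota_t(g^{-1}\lambda o))\longrightarrow\int f\,d\mu\qquad\text{in probability.}
\]
We also define the \emph{collision sum}
\[
\Col(\Lambda,t)=\sum_{\gamma\in\Lambda\setminus\{1\}}\vol(U_t\cap\gamma U_t).
\]
Let $\Lambda'\subset\Lambda$ be a subgroup and let $g$ be uniform in $\Lambda\backslash G$. Unfolding gives
\begin{equation}\label{eq:pairs}
\E\,\#\{(\lambda,\lambda')\in\Lambda^2\mid g^{-1}\lambda,\,g^{-1}\lambda'\in B_t,\ \lambda^{-1}\lambda'\in\Lambda'\setminus\{1\}\}=\frac{\Col(\Lambda',t)}{V(\Lambda)}.
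\end{equation}

\begin{defn}\label{def:admissible}
Consider a sequence of quadruples $(\Lambda,\Lambda',q,j)$, where $q$ is prime, $j\geq1$ is an integer, $\Lambda\subset\Gamma$ is torsion-free with $V(\Lambda)\to\infty$, and $\Lambda'$ is normal in $\Lambda$ with quotient an $\F_q$-vector space. Assume that $\Lambda'$ contains a group $\Gamma(n)$, where the least prime factor of $n$ tends to infinity.

The sequence is \emph{admissible} if the following hold whenever $m_t\asymp q^jV(\Lambda)$.
\begin{itemize}
\item[(E)] For every fixed $b$ prime to $n_0$, the lattices $\Lambda\cap\Gamma(b)$ equidistribute at scale $t$.
\item[(C)] $\Col(\Lambda',t)=o(m_t)$.
\end{itemize}
\end{defn}

\begin{thm}\label{thm:criterion}
If there is an admissible sequence, then there are torsion-free congruence subgroups $\Delta_i\subset\Gamma$, with $V(\Delta_i)\to\infty$, such that $\Pi_{\Delta_i}$ converges in law to the Poisson process of intensity $\mu$.
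\end{thm}

The proof occupies the rest of this section. It uses two integer parameters $a$ and $s$, and we put $M=6^a$. We first pass to the limit along the admissible sequence, then let $s\to\infty$, and finally let $a\to\infty$.

\subsection{The construction}

Let $b$ be a product of $2s$ distinct large primes. The group $\Gamma/\Gamma(b)=\prod_{p\mid b}\GG(\F_p)$ contains a copy of $\F_2^s\times\F_3^s$. Let $\Lambda_0$ be its preimage in $\Lambda$. Far enough along the sequence, $n$ is prime to $bn_0$. By strong approximation, reduction modulo $b$ then gives a surjection
\[
\chi=(\chi_2,\chi_3)\colon\Lambda_0\to\F_2^s\times\F_3^s
\]
with kernel $\Lambda\cap\Gamma(b)$. Let $\phi\colon\Lambda_0\to\Lambda/\Lambda'$ be the natural map.

Choose independent uniformly random linear maps
\[
L\colon\Lambda/\Lambda'\to\F_q^j,\qquad L_2\colon\F_2^s\to\F_2^a,\qquad L_3\colon\F_3^s\to\F_3^a.
\]
They define a random homomorphism
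\[
H=(L\phi,L_2\chi_2,L_3\chi_3)\colon\Lambda_0\to Q=\F_q^j\times\F_2^a\times\F_3^a .
\]
Define $t$ by $m_t=|Q|\,V(\Lambda_0)$. For fixed $a$ and $s$ we have $m_t\asymp q^jV(\Lambda)$.

Independently of these maps, choose $g$ uniformly in a fundamental domain $\mathcal F$ for $\Lambda_0$ in $G$, and choose $y=(y_1,y_2,y_3)$ uniformly in $Q$. Put
\[
\xi_\lambda=\iota_t(g^{-1}\lambda o),\qquad \Xi=\{\xi_\lambda\mid\lambda\in\Lambda_0,\ H(\lambda)=y\}.
\]

\begin{lem}\label{lem:law}
Condition on the linear maps. If $H$ is onto, then $\Xi$ has the law of $\Pi_\Delta$, where $\Delta=\ker H$. Otherwise $\Xi$ is empty with probability at least $1/2$.
\end{lem}

\begin{proof}
If $H$ is onto, then $V(\Delta)=m_t$. Choose $\lambda_y\in H^{-1}(y)$ for each $y$. Then $g^{-1}H^{-1}(y)=(\lambda_y^{-1}g)^{-1}\Delta$, and the sets $\lambda_y^{-1}\mathcal F$ form a fundamental domain for $\Delta$. If $H$ is not onto, its image has index at least two in $Q$.
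\end{proof}

\subsection{The first thinning}

Fix a non-negative $f\in C_c(\DD)$ and put $w=1-e^{-f}$. Choose a non-negative $f_0\in C_c(\DD)$ with $f_0\geq1$ on the support of $f$, and put $c_0=\int f_0\,d\mu$. Let
\[
\mathcal T=\{\lambda\in\Lambda_0\mid f(\xi_\lambda)>0\},\qquad S=\{\lambda\in\mathcal T\mid L\phi(\lambda)=y_1\}.
\]
We call $S$ \emph{good} if $\chi_2$ and $\chi_3$ are both injective on $S$, and
\[
|S|\leq(c_0+1)M,\qquad\Big|\sum_{\lambda\in S}w(\xi_\lambda)-M\int w\,d\mu\Big|\leq M^{2/3}.
\]

\begin{lem}\label{lem:good}
The probability that $S$ is not good is $O_f(M^{-1/3}+M^22^{-s})+o(1)$. Here $o(1)$ refers to the limit along the admissible sequence, with $a$ and $s$ fixed.
\end{lem}

\begin{proof}
Each fiber of $\chi$ is a coset $\lambda_c(\Lambda\cap\Gamma(b))$. The law of $\lambda_c^{-1}g$ in $(\Lambda\cap\Gamma(b))\backslash G$ is at most $6^s$ times the uniform law. So (E) gives, for every $c\in\F_2^s\times\F_3^s$ and every $f'\in C_c(\DD)$,
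\begin{equation}\label{eq:fibers}
q^{-j}\sum_{\chi(\lambda)=c}f'(\xi_\lambda)\longrightarrow6^{-s}M\int f'\,d\mu\qquad\text{in probability.}
\end{equation}

Let $\mathcal T_0$ be the set of $\lambda\in\mathcal T$ whose image under $\phi$ is not shared by another element of $\mathcal T$. Choose $R$ such that $f$ is supported in $C_R$. By \eqref{eq:pairs} and (C),
\[
\E|\mathcal T\setminus\mathcal T_0|\leq\Col(\Lambda',t+R)/V(\Lambda_0)=o(q^j).
\]
Each element of $\mathcal T$ lies in $S$ with probability $q^{-j}$. Hence $S\subset\mathcal T_0$ with probability $1-o(1)$. Also, removing $\mathcal T\setminus\mathcal T_0$ from the sum does not change the limit in \eqref{eq:fibers}.

\medskip

Now condition on $g$. The events $\{\lambda\in S\}$ for $\lambda\in\mathcal T_0$ are pairwise independent, since $z\mapsto Lz-y_1$ is a uniformly random affine map. By \eqref{eq:fibers}, for $g$ outside a set of probability $o(1)$, we have the following.
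\begin{itemize}
\item[-] The sum of $w(\xi_\lambda)$ over $S\cap\mathcal T_0$ has mean $M\int w\,d\mu+o(1)$ and variance $O_f(M)$.
\item[-] The size of $S\cap\mathcal T_0$ has mean at most $c_0M+o(1)$ and variance $O_f(M)$.
\item[-] For $p=2,3$, the expected number of pairs of distinct elements of $S\cap\mathcal T_0$ with the same value of $\chi_p$ is at most $p^s(p^{-s}c_0M)^2+o(1)$.
\end{itemize}
The inequalities of Chebyshev and Markov conclude the proof.
\end{proof}

\subsection{The second thinning}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $Y(f)$ be the conditional expectation of $e^{-\Xi(f)}$ given $L,L_2,L_3$. We claim that, in the iterated limit,
\begin{equation}\label{eq:variance}
\E\,(Y(f)-\mathcal L(f))^2\longrightarrow0 .
\end{equation}

Take an independent copy $(g',y')$ of $(g,y)$, and define $\Xi'$ and $S'$ using the same linear maps. Then $\E\,Y(f)^2=\E\,e^{-\Xi(f)-\Xi'(f)}$. Condition on $L,g,g',y_1,y_1'$, which determine $S$ and $S'$. By Lemma \ref{lem:good} we may assume that both sets are good.

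For $p=2,3$ we label the disjoint union $S\sqcup S'$ by vectors of $\F_p^{s+2}$. An element $\lambda\in S$ gets the label $(\chi_p(\lambda),1,0)$, and an element $\lambda\in S'$ gets the label $(\chi_p(\lambda),0,1)$. These labels are pairwise linearly independent. The two maps
\[
(z,\alpha,\beta)\longmapsto L_pz-\alpha y_p-\beta y_p',\qquad p=2,3,
\]
are independent uniformly random linear maps. The elements whose labels are killed by both are exactly those which contribute to $\Xi(f)+\Xi'(f)$.

We apply Proposition \ref{prop:hash} with the weights given by $w$. This yields $\E\,Y(f)^2\to\mathcal L(f)^2$. Applying it with weight zero on $S'$ yields $\E\,Y(f)\to\mathcal L(f)$. This proves \eqref{eq:variance}.

\medskip

Given $i\geq4$, we can therefore choose $a$, then $s$, then a term of the admissible sequence with $V(\Lambda)\geq i$, and finally the linear maps, so that
\[
|Y(f_k)-\mathcal L(f_k)|<1/i\qquad\text{for } k=1,\dots,i .
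\]
Then $Y(f_1)<1/2$, so $H$ is onto by Lemma \ref{lem:law}. The group $\Delta_i=\ker H$ is torsion-free and contains $\Gamma(bn)$. By the same lemma, $\E\,e^{-\Pi_{\Delta_i}(f_k)}=Y(f_k)$. Hence \eqref{eq:laplace} holds for every $f_k$.
\end{proof}

\section{Equidistribution and collisions}\label{sec:spectral}

It remains to find admissible sequences. We begin with a variance estimate of the kind used in \cite{SX,GK2}.

\subsection{A spectral estimate}

Let $\Lambda\subset\Gamma$ be a torsion-free subgroup of finite index. Let $(e_i)_{i\geq0}$ be an orthonormal basis of $L^2(\Lambda\backslash\X)$ consisting of joint eigenfunctions of the invariant differential operators, with $e_0$ constant. Let $\tau_i$ be the Laplace eigenvalue of $e_i$, and let $\nu_i\in\mathfrak a_{\mathbb C}^*$ be its spectral parameter. We normalize so that tempered parameters are imaginary and $\nu_0=\rho$. Let $\theta_i$ be the least $\theta\geq0$ such that $\re\nu_i$ lies in the convex hull of $\theta W\rho$. We say that $\Lambda$ has \emph{spectral exponent at most $\theta$} if $\theta_i\leq\theta$ for all $i\geq1$.

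\begin{defn}\label{def:density}
The group $\Gamma$ satisfies the \emph{density hypothesis} if the groups $\Gamma(n)$ have spectral exponent at most some fixed $\theta<1$, and if there is $C$ such that for these groups
\[
\#\{i\mid\theta_i\geq\vartheta,\ \tau_i\leq\tau\}\ll_\epsilon(1+\tau)^C\,V(\Gamma(n))^{1-\vartheta+\epsilon}
\]
for all $\epsilon>0$, $\tau\geq0$ and $\vartheta\in[0,1]$.
\end{defn}

The first condition is known, by Clozel's solution of conjecture $(\tau)$ \cite{Cl}. The second is the spherical form of the conjecture of \cite{SX}; see \cite{GK2,Lut}.

\begin{prop}\label{prop:spectral}
Let $\Lambda$ run through subgroups as above with spectral exponent at most $\theta$, and let $t\to\infty$ with $V=V(\Lambda)\leq m_t^2$. Put $P=m_t^\theta$. If the groups $\Lambda$ are principal congruence subgroups and the density hypothesis holds, one may instead put $P=(1+m_t/V)^\theta$. Then:
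\begin{itemize}
\item[(i)] $\Col(\Lambda,t)\leq m_t^{1+o(1)}(m_t/V+P)$;
\item[(ii)] if $VP\leq m_t^{1-\epsilon}$ for a fixed $\epsilon>0$, then $\Lambda$ equidistributes at scale $t$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $R$ and a smooth, compactly supported, bi-$K$-invariant probability density $\psi$ on $G$. Let $F\colon G\to[-1,1]$ be measurable and supported in $B_{t+R}$, and put
\[
\Phi(g)=\sum_{\lambda\in\Lambda}(F*\psi)(g^{-1}\lambda).
\]
We first prove that
\begin{equation}\label{eq:L2}
\Big\|\Phi-\frac1V\int_GF\Big\|^2_{L^2(\Lambda\backslash G)}\leq m_t^{1+o(1)}P .
\end{equation}

Let $\pi$ be the representation of $G$ on $L^2(\Lambda\backslash G)$. Then $\Phi=\pi(F)\Psi$, where $\Psi(g)=\sum_\lambda\psi(g^{-1}\lambda)$. Write $\Psi=\sum c_ie_i$. Since $\Lambda\subset\Gamma$, the function $\Psi$ is bounded independently of $\Lambda$. It has integral one, so $\sum|c_i|^2=O(1)$. The $e_i$ generate mutually orthogonal subrepresentations, so the left side of \eqref{eq:L2} equ 
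$\sum_{i\geq1}|c_i|^2\|\pi(F)e_i\|^2$.

The spherical functions $\varphi_\nu$ satisfy \cite[Section 4.6]{GV}
\[
|\varphi_{\nu_i}|\leq\varphi_{\re\nu_i}\leq e^{\theta_i\ell/2}\varphi_0\ll(1+\ell)^{O(1)}e^{(\theta_i-1)\ell/2},
\]
and the set $\{\ell\leq T\}$ has measure $\ll(1+T)^{O(1)}e^T$. The set $B=B_{t+R}$ is bi-$K$-invariant. So the functional equation of spherical functions and \eqref{eq:length} give
\begin{align*}
\|\pi(F)e_i\|^2&\leq\int_B\int_B\varphi_{\re\nu_i}(g^{-1}g')\,dg\,dg'\\
&=\int_B\varphi_{\re\nu_i}(g^{-1})\,dg\int_B\varphi_{\re\nu_i}(g')\,dg'\leq m_t^{1+\theta_i+o(1)},
\end{align*}
uniformly in $i$. This proves \eqref{eq:L2} with $P=m_t^\theta$.

\medskip

Now suppose that $\Lambda$ is principal and that the density hypothesis holds. Let $I=\{i\mid\theta_i\geq\vartheta,\ \tau_i\leq\tau\}$. Since $\Lambda$ is normal in $\Gamma$, the function $\sum_{i\in I}|e_i|^2$ is $\Gamma$-invariant. Its integral over the unit ball around $o$ is therefore $O(|I|/V)$. By the Sobolev inequality,
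\[
\sum_{i\in I}|e_i(o)|^2\ll(1+\tau)^{O(1)}|I|/V .
\]
As $\psi$ is smooth, $|c_i|\ll_A(1+\tau_i)^{-A}|e_i(o)|$ for every $A$. Summing over dyadic ranges of $\tau$, we obtain $\sum_{\theta_i\geq\vartheta}|c_i|^2\ll_\epsilon V^{-\vartheta+\epsilon}$. Cutting $[0,\theta]$ into intervals of length at most $\epsilon$, we conclude that the left side of \eqref{eq:L2} is at most $m_t^{1+o(1)}\max_{0\leq\vartheta\leq\theta}(m_t/V)^\vartheta$. This proves \eqref{eq:L2} in the second case.

\medskip

For (i), take $F=1_{B_{t+R}}$ with $R$ so large that $F*\psi\geq1_{B_t}$. By \eqref{eq:pairs} we have $\Col(\Lambda,t)\leq\|\Phi\|^2$. Then \eqref{eq:L2} bounds this by $m_{t+R}^2/V+m_t^{1+o(1)}P$.

For (ii), let $f\in C_c(\DD)$ be supported in $C_R$ with $|f|\leq1$, and take $F(g)=f(\iota_t(go))$. The random variable $V\Phi/m_t$ has mean $m_t^{-1}\int F$, which tends to $\int f\,d\mu$. By \eqref{eq:L2} its variance is at most $VPm_t^{-1+o(1)}$, which tends to zero.

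It remains to remove $\psi$. The function $f$ is uniformly continuous and $\delta$ is Lipschitz. So, given $\eta>0$, we can choose $\psi$ supported so close to $K$ that $|F*\psi-F|\leq\eta1_{B_{t+R+1}}$ for all $t$. Replacing $F*\psi$ by $F$ then changes $V\Phi/m_t$ by $O(\eta)$ in mean absolute value.
\end{proof}

\subsection{Products of hyperbolic planes and \texorpdfstring{$3$}{3}-spaces}

\begin{prop}\label{prop:quaternion}
For $\X=(\HH^2)^u\times(\HH^3)^v$ there is a lattice $\Gamma$ which has an admissible sequence for every gauge.
\end{prop}

\begin{proof}
Choose a number field $k$ of degree $r\geq7$ with exactly $v$ complex places and more than $u$ real places. Let $D$ be a quaternion algebra over $k$ which is split at exactly $u$ real places. It is a division algebra. Let $\mathcal O$ be a maximal order, and let $\Gamma$ be its group of elements of reduced norm one. Thus $\dim\GG=3r$ and $\Gamma(n)=\Gamma\cap(1+n\mathcal O)$.

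The archimedean exponents of cuspidal representations of $\GL_2$ over any number field are at most $7/64$ \cite{BB}, while the trivial representation has exponent $1/2$. By the Jacquet--Langlands correspondence, all congruence subgroups of $\Gamma$ have spectral exponent at most $7/32$.

For large primes $q$, put $\Lambda=\Gamma(q)$, $\Lambda'=\Gamma(q^2)$ and $j=r-1$. Then $V(\Lambda)\asymp q^{3r}$, and we consider $m_t\asymp q^{4r-1}$. Since $\frac{25}{32}(4r-1)>3r$ for $r\geq7$, Proposition \ref{prop:spectral}(ii) gives (E).

\medskip

Suppose that $U_t\cap\gamma U_t\neq\emptyset$ for some $\gamma\in\Lambda'\setminus\{1\}$. Then $\gamma=g^{-1}g'$ with $g,g'\in B_t$. We have $\Nrd(\gamma-1)=2-\operatorname{Trd}(g^{-1}g')$. We also have $e^{\ell(g)}\asymp\prod_\sigma\|g_\sigma\|^{2[k_\sigma:\R]}$, where $\sigma$ runs over the archimedean places. Hence \eqref{eq:length} gives
\[
|N_{k/\Q}\Nrd(\gamma-1)|\ll e^{(\ell(g)+\ell(g'))/2}\leq q^{4r-1+o(1)}.
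\]
But the left side is a non-zero multiple of $q^{4r}$. So for large $q$ there is no such $\gamma$, and $\Col(\Lambda',t)=0$.
\end{proof}

\subsection{The space \texorpdfstring{$\SL(d,\R)/\SO(d)$}{SL(d,R)/SO(d)}}

Let $D$ be a central division algebra of degree $d$ over $\Q$ which splits over $\R$ and remains a division algebra at some prime $p_0$. Let $\mathcal O$ be a maximal order, and let $\Gamma\subset\SL(d,\R)$ be its group of elements of reduced norm one. We take $n_0$ divisible by $p_0$.

\begin{lem}\label{lem:generic}
Congruence subgroups of $\Gamma$ of level prime to $p_0$ have spectral exponent at most $2/d$.
\end{lem}

\begin{proof}
The parameter of a non-constant eigenfunction comes from an infinite-dimensional automorphic representation of $D^\times$ \cite[Chapter 4]{HS}. Since the level is prime to $p_0$, its component at $p_0$ is a character. By \cite{Ba} it transfers to a discrete automorphic representation $\pi$ of $\GL_d$ with the same archimedean component. Moreover, $\pi_{p_0}$ has the cuspidal support of a twist of the Steinberg representation, which is a segment of $d$ characters.

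We use the bound $1/2$ for the exponents of unramified components of cuspidal representations \cite{LRS}. By \cite{MW}, $\pi$ is built from $k$ shifted copies of a cuspidal representation $\sigma$ of $\GL_{d/k}$. Here $k<d$, because $\pi$ is not a character. Suppose that $k>1$. Then the cuspidal support of $\sigma_{p_0}$ consists of at least two characters, whose exponents form a progression of difference $k$. So $\sigma_{p_0}$ is a twist of an unramified principal series with an exponent at least $1$, which is impossible.

Hence $\pi$ is cuspidal, and the coordinates of $\re\nu_i$ lie in $[-1/2,1/2]$. They have sum zero, so the sum of the $l$ largest is at most
\[
\frac{\min(l,d-l)}2\leq\frac2d\cdot\frac{l(d-l)}2 .
\]
The corresponding sum for $\rho$ is $l(d-l)/2$, and the lemma follows.
\end{proof}

Here $\Gamma(q^2)$ may have collisions. We remove most of them by passing to the stabilizer of a well chosen line modulo a second prime.

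\begin{prop}\label{prop:SLd}
If $d\geq20$, then $\Gamma$ has an admissible sequence for every gauge.
\end{prop}

\begin{proof}
Let $q$ be a large prime and let $p\asymp q^{16}$ be another prime. Identify $\mathcal O/p\mathcal O$ with $M_d(\F_p)$. For a line $\mathfrak l\subset\F_p^d$, let $\Gamma_{\mathfrak l}$ be its stabilizer in $\Gamma$. Put
\[
\Lambda=\Gamma(q)\cap\Gamma_{\mathfrak l},\qquad\Lambda'=\Gamma(q^2)\cap\Gamma_{\mathfrak l},\qquad j=(d-1)(d-15).
\]
Then $V(\Lambda)\asymp q^{(d-1)(d+17)}$, and we consider $m_t\asymp q^{2(d^2-1)}$. For $d\geq20$ we have $d+17<2(d+1)(1-2/d)$. So (E) holds for every choice of $\mathfrak l$, by Lemma \ref{lem:generic} and Proposition \ref{prop:spectral}(ii).

\medskip

Define $T$ by $m_T=q^{2(d^2-1)}\log q$, so that $t\leq T$ for large $q$. Proposition \ref{prop:spectral}(i) gives
\begin{equation}\label{eq:col}
\Col(\Gamma(q^2),T)\leq m_T\,q^{4d-4/d+o(1)}.
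\end{equation}
Let $\gamma$ contribute to this sum, and write $\gamma=g^{-1}g'$ with $g,g'\in B_T$. We claim that every eigenspace of $\gamma$ in $\F_p^d$ has dimension at most $3d/4$.

Writing $\kappa(g)=(\kappa_1,\dots,\kappa_d)$, we have
\[
\ell(g)\geq\sum_{i\leq l<i'}(\kappa_i-\kappa_{i'})=d(\kappa_1+\dots+\kappa_l).
\]
So all minors of $g$ are $O(e^{\ell(g)/d})$, and similarly for $g'$.

Suppose that an eigenvalue $z\in\F_p$ has an eigenspace of dimension greater than $3d/4$. By the pigeonhole principle there are integers $\alpha$ and $\beta\neq0$, of absolute value at most $\sqrt p$, with $\alpha\equiv\beta z$ modulo $p$. The element $\gamma$ is not a scalar, so $\beta\gamma-\alpha$ is a non-zero element of a division algebra. Its reduced norm is thus a non-zero integer, and it is divisible by $p^{\lceil3d/4\rceil}$. On the other hand, expanding in minors gives
\[
|\Nrd(\beta\gamma-\alpha)|=|\det(\beta g'-\alpha g)|\leq p^{d/2}m_T^{2/d+o(1)}=p^{3d/4}q^{-4/d+o(1)}.
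\]
This is a contradiction for large $q$, and the claim follows.

\medskip

By the claim, $\gamma$ fixes a proportion $O(p^{-d/4})=O(q^{-4d})$ of all lines. Averaging over the lines and using \eqref{eq:col}, we find $\mathfrak l$ with $\Col(\Lambda',T)\leq m_T\,q^{-4/d+o(1)}$. For this line (C) holds.
\end{proof}

\subsection{General symmetric spaces}

\begin{prop}\label{prop:general}
If $\Gamma$ satisfies the density hypothesis, then it has an admissible sequence for every gauge.
\end{prop}

\begin{proof}
Let $r=\dim\GG\geq3$, and let $q$ be a large prime. For a prime $p\in[\sqrt q,2\sqrt q]$, put $\Lambda=\Gamma(pq)$, $\Lambda'=\Gamma(pq^2)$ and $j=1$. We consider $m_t\asymp qV(\Lambda)\asymp q^{1+3r/2}$. Proposition \ref{prop:spectral}(ii) applies with $P\asymp q^\theta$, and gives (E) for every choice of $p$.

Define $T$ by $m_T=q^{1+3r/2}\log q$. Then $m_T\leq V(\Gamma(q^2))\asymp q^{2r}$ for large $q$. So Proposition \ref{prop:spectral}(i) gives $\Col(\Gamma(q^2),T)\leq m_T^{1+o(1)}$.

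An element $\gamma\neq1$ which contributes to this sum is an integer matrix with entries of size $q^{O(1)}$. It therefore lies in $\Gamma(p)$ for only $O(1)$ of the available primes $p$. Averaging over these primes, we find $p$ with $\Col(\Lambda',T)\leq m_T\,q^{-1/2+o(1)}$. This gives (C).
\end{proof}

Theorem \ref{thm:main} follows from Theorem \ref{thm:criterion} together with Propositions \ref{prop:quaternion} and \ref{prop:SLd}. Theorem \ref{thm:conditional} follows from Theorem \ref{thm:criterion} and Proposition \ref{prop:general}.

\section{Geometry of the Dirichlet domains}\label{sec:corollaries}

\subsection{Distances}

\begin{proof}[Proof of Corollary \ref{cor:distance}]
The ball $U_{t_i+R}$ covers the image of $go$ in $\Delta_i\backslash\X$ exactly $|\Pi_{\Delta_i}\cap C_R|$ times. By Lemma \ref{lem:consequences}, this number converges in law to a Poisson variable of mean $e^{hR}$. It is zero exactly when $\delta(go,\Delta_io)>t_i+R$. Finally, a ball of volume $cV_i$ has radius $t_i+h^{-1}\log c+o(1)$, by Proposition \ref{prop:measure}.
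\end{proof}

\subsection{Dirichlet--Selberg polyhedra}

For the Selberg invariant, the elements of $\DD$ are the functions $x\mapsto\frac12\log\frac1d\Tr(xA)$, where $A\neq0$ is positive semidefinite. Bisectors are projective hyperplanes, so cells and sides are projectively convex.

\begin{proof}[Proof of Corollary \ref{cor:facets}]
By \cite[Section 7.2]{DRW}, the limit tessellation is almost surely locally finite, has more than one cell, and has bounded sides. The measure $\mu$ is smooth on the manifold of matrices of corank one, so almost surely no three matrices of the Poisson process lie on a line. Consequently, at a generic point $x$ of a facet exactly two functions $\xi,\xi'$ are minimal, and $\xi-\xi'$ changes sign near $x$.

Choose $R$ so that, with probability at least $3/4$, the open Riemannian ball $B(o,R)$ contains a facet. For such a facet, with $x,\xi,\xi'$ as above, the following conditions are stable under small perturbations of the configuration:
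\begin{itemize}
\item[-] near $x$, the functions $\xi$ and $\xi'$ are smaller than all the others;
\item[-] the difference $\xi-\xi'$ changes sign near $x$;
\item[-] at no point of $\partial B(o,R)$ are $\xi$ and $\xi'$ both minimal.
\end{itemize}
We apply Lemma \ref{lem:consequences}. For large $i$, with probability at least $1/2$, the Dirichlet tessellation of $\Delta_i$ has a facet which meets $B(go,R)$ and misses its boundary. Being convex, this facet is contained in $B(go,R)$.

A given $\Delta_i$-orbit of facets can play this role only for a set of points $go\in\Delta_i\backslash\X$ of volume at most $\vol B(o,R)$. Hence there are at least $V_i/(2\vol B(o,R))$ orbits of facets, and each orbit contains a facet of the Dirichlet domain.
\end{proof}

\end{document}
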